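\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\sE}{\mathsf E}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sW}{\mathsf W}
\newcommand{\sh}{\mathsf h}
\newcommand{\se}{\mathsf e}
\newcommand{\GG}{\mathbb G}
\newcommand{\tw}{\tilde\omega}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\rmd}{{\rm d}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\norm}[1]{\Vert #1\Vert}
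\newcommand{\mean}[1]{\langle #1\rangle}

\title{Anharmonic crystal with rare velocity flips:\\ thermal conductivity and kinetic theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a pinned crystal in dimension $d\ge3$, at temperature $T$, with a quartic on-site potential of strength $\lambda$ and velocity flips at a small rate $\gamma$. Its Green--Kubo conductivity is defined by sending the volume and the time to infinity at fixed $\lambda$ and $\gamma$, so it is not determined by the kinetic scaling limit. We prove that the linearized phonon Boltzmann equation nevertheless gives its exact asymptotics as $\lambda T\to0$, with a power law error bound. The flips may be rarer than the phonon collisions by a power of the coupling. For $\gamma=(\lambda T)^{2+\varepsilon}$ the conductivity is asymptotic to $\kappa_{\rm P}(\lambda T)^{-2}$, where $\kappa_{\rm P}$ is the constant predicted by Peierls' theory for the crystal without noise. The same holds for the linear response of the position-momentum correlations to a temperature gradient.
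\end{abstract}

\tableofcontents

\section{Introduction}

We consider a lattice of oscillators with harmonic nearest neighbour coupling and a weakly anharmonic pinning. The Hamiltonian motion is interrupted by independent sign changes of the velocities. This noise conserves energy and goes back to \cite{FFL}. For harmonic chains the model is well understood. Thermalization was proven in \cite{L14}, and Lukkarinen, Marcozzi and Nota \cite{LMN} computed the first correction to local equilibrium. They found that kinetic theory predicts this correction and the conductivity correctly, although both concern times far beyond those on which the kinetic equation is derived. They pointed to three-dimensional anharmonic crystals as the case in which this should be understood.

For such crystals the prediction is due to Peierls \cite{Pe}; see \cite{Sp1,ALS} for its modern form. With a quartic potential of strength $\lambda$, phonons collide at a rate of order $(\lambda T)^2$, and the conductivity should be $(\lambda T)^{-2}$ times a matrix element of the inverse linearized collision operator. A proof has to derive the collision operator from the nonlinear dynamics. It also has to exchange the limit $\lambda\to0$ with the infinite time integral in the Green--Kubo formula.

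Earlier work addresses the first task in related models. Lukkarinen and Spohn \cite{LS} obtained the kinetic damping of equilibrium field correlations for the lattice nonlinear Schr\"odinger equation, for short kinetic times. Deng and Hani \cite{DH1,DH2} derived the wave kinetic equation from the continuum Schr\"odinger equation on bounded intervals of kinetic time. For oscillator chains the results stop before the kinetic time; see \cite{VW} and the review \cite{GLM}. On the infinite time side, Bricmont and Kupiainen \cite{BK} obtained Fourier's law within a closure approximation. Bernardin and Olla \cite{BO} proved existence of, and bounds for, the Green--Kubo conductivity of anharmonic chains with flips. Bounds and expansions at small noise for disordered or weakly coupled chains are given in \cite{BH,BHLLO}. To our knowledge, the infinite time conductivity of an anharmonic crystal has not been identified with Peierls' value, with or without noise.

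The goal of this paper is to make this identification for $d\ge3$. The flips serve as a regularization. They may be so rare that a phonon undergoes $(\lambda T)^{-\varepsilon}$ deterministic collisions before a flip affects it, and then they do not appear in the limit.

The proof has two parts. In Section \ref{sec:uniform} we bound the response to a temperature gradient, uniformly in the time cut-off. The flips do not act on functions that are even in each velocity, so there is no spectral gap to use. We show that the only parts of the response which can be large are products of long wave energy modes, and we subtract these exactly. In Section \ref{sec:kinetic} we invert the generator approximately, using a cascade in which one phonon at a time splits into three. A flux inequality controls the cascade up to a degree which is a power of $1/\lambda$, with no summation over Feynman graphs. Pairing the two constructions gives the result.

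Several ideas are borrowed. The use of Wick polynomials of a non-Gaussian measure in kinetic theory is from \cite{LM}. That flips and Hamiltonian motion together exchange kinetic energy is the mechanism of \cite{FFL}. Truncating a resolvent equation in the polynomial degree is familiar from \cite{LQSY}. Replacing returns from higher degree by a self-energy is related to \cite{ESY,CGT}. We also use Kato's smoothing estimate \cite{Ka}.

Section \ref{sec:model} defines the model. Section \ref{sec:main} states the result and reduces it to two propositions. Section \ref{sec:disc} discusses what remains open, in particular the case $\gamma=0$. The two Appendices contain the oscillatory integral and equilibrium estimates.

\section{The velocity flip model with anharmonic pinning}\label{sec:model}

Fix $d\ge3$ and $\omega_0>0$. On $\Lambda=(\Z/L\Z)^d$ let $\Phi=\omega_0^2-\Delta$ and
\[
H=\frac12\sum_xp_x^2+\cU(q),\qquad \cU(q)=\frac12\,q\cdot\Phi q+\frac\lambda4\sum_xq_x^4 .
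\]
Write $\cU_x=\partial_{q_x}\cU$, and let $S_x$ reverse the sign of $p_x$. The generator is $\cL=\cA+\gamma\cS$, where
\[
\cA=\sum_x\cA_x,\qquad \cA_x=p_x\partial_{q_x}-\cU_x\partial_{p_x},\qquad \cS F=\frac12\sum_x(F\circ S_x-F).
\]
The Gibbs measure $\mu\propto e^{-H/T}$ is stationary, and $\mean{\cdot}$ denotes its expectation. In $L^2(\mu)$ the operator $\cA$ is skew-adjoint and $\cS$ is self-adjoint. Rescaling $(q,p)$ by $\sqrt T$ turns $(\lambda,T)$ into $(\lambda T,1)$, so we set $T=1$.

The energy density and its current are
\[
e_x=\tfrac12p_x^2+\tfrac12q_x(\Phi q)_x+\tfrac\lambda4q_x^4,\qquad
j^i_x=\tfrac12(q_xp_{x+\mathbf e_i}-q_{x+\mathbf e_i}p_x).
\]
They satisfy $\cL(\beta\cdot e)=\nabla\beta\cdot j$ for all $\beta:\Lambda\to\mathbb R$, where $\nabla$ is the forward difference. Let $\tau_y$ be the translations and put
\[
\Sigma F=|\Lambda|^{-1/2}\sum_y\tau_yF,\qquad J^x=\tfrac12\Sigma(q_0p_x-q_xp_0),\qquad J=J^{\mathbf e_1}.
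\]
For the stationary process and $\eta>0$ define
\begin{equation}\label{eq:GK}
\kappa_L(\eta,x)=\int_0^\infty e^{-\eta t}\,\mathbb E[J(0)J^x(t)]\,\rmd t .
\end{equation}
This is the Green--Kubo expression for the response of a position-momentum correlation to a temperature gradient. The upper and lower thermal conductivities are
\[
\kappa^+=\limsup_{\eta\to0}\limsup_{L\to\infty}\kappa_L(\eta,\mathbf e_1),\qquad
\kappa^-=\liminf_{\eta\to0}\liminf_{L\to\infty}\kappa_L(\eta,\mathbf e_1).
\]

Next we recall the kinetic prediction. On $\T^d=[-\pi,\pi)^d$, with normalized measure $\rmd k$, let
\[
\omega(k)^2=\omega_0^2+2\sum_i(1-\cos k_i),\qquad \varphi_x(k)=\frac{\sin(k\cdot x)}{\omega(k)},\qquad v=\partial_1\omega=\varphi_{\mathbf e_1}.
\]
The linearized collision operator $\cC$ on $L^2(\T^d)$ is given by
\begin{equation}\label{eq:C}
\mean{f,\cC f}=\frac{9\pi}{16}\int\frac{\rmd k_1\rmd k_2\rmd k_3}{(\omega_1\omega_2\omega_3\omega_4)^2}\,
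\delta(\Omega)\,(\omega_1f_1+\omega_2f_2-\omega_3f_3-\omega_4f_4)^2 .
\end{equation}
Here $k_4=k_1+k_2-k_3$, $\omega_i=\omega(k_i)$, $f_i=f(k_i)$ and $\Omega=\omega_1+\omega_2-\omega_3-\omega_4$. The symbol $\pi\delta(\Omega)$ stands for $\int_0^\infty\cos(t\Omega)\rmd t$, with the time integral performed last. The following is proven in Appendix \ref{app:osc}.

\begin{lemma}\label{lem:C}
We have $\cC=2\nu+\cC_1\ge0$, where $\nu$ is a continuous, strictly positive function and $\cC_1$ is compact from $L^2(\T^d)$ to $C(\T^d)$. On odd functions $\cC$ has a bounded inverse. In particular, $\kappa_{\rm P}:=\mean{v,\cC^{-1}v}\in(0,\infty)$.
\end{lemma}

\section{The Green--Kubo formula at weak coupling}\label{sec:main}

\subsection{The main result}

\begin{theorem}\label{thm}
Let $d\ge3$ and $\omega_0>0$. There are $\varepsilon,\lambda_0>0$ with the following property. Suppose that
\[
0<\lambda\le\lambda_0,\qquad \gamma=c\lambda^2,\qquad \lambda^{\varepsilon}\le c\le\lambda^{-\varepsilon}.
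\]
Then for every $0<\eta\le\lambda^4$ and every $x\in\Z^d$ with $|x|\le1/\lambda$,
\begin{equation}\label{eq:main}
\limsup_{L\to\infty}\left|\lambda^2\kappa_L(\eta,x)-\mean{\varphi_x,(c+\cC)^{-1}v}\right|\le\lambda^{2\varepsilon}.
\end{equation}
\end{theorem}

There is no lower bound on $\eta$, so the infinite time limit can be taken at fixed $\lambda$ and $\gamma$. Restoring the temperature and using Lemma \ref{lem:C} gives Peierls' law.

\begin{corollary}
If $\lambda T\le\lambda_0$ and $\gamma=(\lambda T)^{2+\varepsilon}$, then $|(\lambda T)^2\kappa^\pm-\kappa_{\rm P}|\le C(\lambda T)^\varepsilon$. More generally, $(\lambda T)^2\kappa^\pm\to\kappa_{\rm P}$ whenever $\lambda T\to0$ and $(\lambda T)^{2+\varepsilon}\le\gamma=o((\lambda T)^2)$.
\end{corollary}

For $c$ of order one, \eqref{eq:main} says that the two scattering mechanisms add at the level of collision operators. Dropping $\cC$ gives the harmonic conductivity $\gamma^{-1}\int v^2$ and the position-momentum correction of \cite{LMN}.

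\subsection{Conventions and Wick polynomials}

Let $N$ be a multiple of $8$ with $\lambda^{-2\varepsilon}\le N\le2\lambda^{-2\varepsilon}$. Then $N^{-1/2}\le c\le N^{1/2}$. \emph{We write $A\lesssim B$, or $A=O(B)$, if $|A|\le CN^CB$.} Constants $C$ and exponents $b>0$ depend only on $d$ and $\omega_0$, and may change from line to line. The number $\varepsilon$ is chosen after all of them, so a power of $N$ can always be absorbed in a power of $\lambda$. Then $\lambda$ is taken small, and finally $L$ is taken large depending on $\lambda$, $c$ and $\eta$. We use the scales
\[
\ell_0=\lambda^{-4/5},\qquad \rho=\lambda^{17/20},\qquad \ell_1=\lambda^{-9/10}.
\]

Set $\tw^2=\omega^2+3\lambda\mean{q_0^2}$, and use the variables $X_{x,1}=(\tw q)_x$ and $X_{x,2}=p_x$. Let $\mathfrak h=\ell^2(\Lambda\times\{1,2\})$, and let $\cF_n$ be the space of symmetric tensors in $\mathfrak h^{\otimes n}$. We call $n$ the \emph{degree} and the $n$ arguments \emph{legs}. A leg with second index $2$ is a momentum leg. All operators are restricted to degrees at most $N$. As usual, $\dG(g)$ is the sum of the actions of a one-leg operator $g$ on the individual legs.

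With $\cE(\xi)=\sum_n\xi^{\otimes n}/\sqrt{n!}$, the Wick map $\sW$ from tensors to polynomials is defined by the identity of formal power series
\[
\sW\cE(\xi)=e^{\xi\cdot X}/\mean{e^{\xi\cdot X}}.
\]
The \emph{symbol} of an operator $\mathsf T$ is $\mean{\cE(\xi),\mathsf T\cE(\zeta)}$. Annihilating a leg has norm at most $\sqrt N$. Therefore
\begin{equation}\label{eq:rule}
\text{multiplying a symbol by }\mean{\xi^{\otimes r},k\,\zeta^{\otimes s}}\text{ multiplies the norm by at most }N^{(r+s)/2}\norm k .
\end{equation}
The input from equilibrium is the following bound, proven in Appendix \ref{app:gibbs}. We write $\diam$ for the diameter of the set of sites in a configuration.

\begin{lemma}\label{lem:cum}
Consider a joint cumulant of $r$ variables $X$ and $s$ variables $e_x$ or $j_x^i$, with $r\ge2$. Multiply its absolute value by $e^{\diam/(C(r+s))}$ and sum over all sites but one. If $(r,s)\ne(2,0)$, the result is at most
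\[
(r+s)^{C(r+s)}\lambda^{\lceil(r-2s)_+/4\rceil}.
\]
It vanishes for odd $r$. For $(r,s)=(2,0),(2,1)$ the cumulant differs by at most $C\lambda$, in this norm, from its value in the harmonic crystal with dispersion relation $\tw$.
\end{lemma}

The symbol of $\sW^*\sW$ is $e^{\xi\cdot\zeta}$ times the exponential of the remaining mixed cumulant terms. Expanding this exponential and using Schur's test and \eqref{eq:rule}, we get
\begin{equation}\label{eq:gram}
\norm{\sW^*\sW-1}\lesssim\lambda .
\end{equation}

A \emph{contact operator} $Z$ on a set $I$ of legs evaluates these legs at $(x+z_i,\alpha_i)$, $i\in I$, for fixed $z_i,\alpha_i$, and keeps $x$ as a free variable. It has norm at most one. A translation invariant vertex with a summable kernel is an $\ell^1$ combination of bounded operators composed with contact operators on its incoming legs. All estimates below are uniform in $z_i$ and $\alpha_i$. The notation $\sup_Z$ refers to contact operators on two legs.

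Let $a_x^*$ and $b_x^*$ be the creation operators of $q_x$ and $p_x$. Write $\xi\cdot X=\alpha\cdot q+\beta\cdot p$, and let $\mean{\cdot}_\xi$ be the expectation tilted by $e^{\xi\cdot X}$. On $\sW\cE(\xi)$, the operator $\cA$ acts as multiplication by $\alpha\cdot p-\beta\cdot\Phi q-\lambda\beta\cdot q^3$. Multiplication by $q_x^3$ acts as
\[
\partial_{\alpha_x}^3+3\mean{q_x}_\xi\,\partial_{\alpha_x}^2+3\mean{q_x^2}_\xi\,\partial_{\alpha_x}+\mean{q_x^3}_\xi .
\]
All terms without a derivative cancel, because $\mean{\cA e^{\xi\cdot X}}=0$. Expanding the tilted expectations in cumulants gives $\cL\sW=\sW\sL$, with
\begin{gather}
\sL=A_0+\lambda(A_++A_\circ+A_-)+\gamma S+\lambda^2A_r,\label{eq:L}\\
A_+=-\sum_xa_x^{*3}b_x,\qquad A_\circ=-3\sum_xa_x^{*2}a_xb_x,\qquad A_-=-3\sum_xa_x^*a_x^2b_x.\notag
\end{gather}
Here $A_0$ generates the unitary harmonic evolution $U_t$ with dispersion relation $\tw$. On one leg it has the two \emph{branches} $A_0=\pm i\tw(k)$. The operator $-S$ counts the sites which carry an odd number of momentum legs. The remainder $A_r$ consists of vertices with at least two incoming and at most two outgoing legs. If $N_p$ is the number of momentum legs, Lemma \ref{lem:cum} gives
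\begin{equation}\label{eq:rem}
\norm{\sL-A_0}\lesssim\lambda,\qquad \norm{A_r\phi}+\norm{(S+N_p)\phi}\lesssim\sup_Z\norm{Z\phi}\quad(\phi\in\cF_n).
\end{equation}

For real odd $f$, define $\phi_f\in\cF_2$ by $\sW\phi_f=\Sigma\,(p_0(F*q)_0)$, where $\hat F=-i\tw f$. This is the sum of the normal mode energies with weights $f$, and $\norm{\phi_f}^2$ is the Riemann sum for $\int f^2$. These are precisely the translation invariant vectors in $\cF_2$ which are odd under $x\mapsto-x$. Since $F$ is odd and covariances are even,
\begin{equation}\label{eq:phif}
A_0\phi_f=A_\circ\phi_f=A_r\phi_f=0,\qquad S\phi_f=-\phi_f .
\end{equation}
Also $J^x=\sW\phi_f$ with $f=\sin(k\cdot x)/\tw=\varphi_x+O(\lambda)$.

\subsection{Dispersion}

The next lemma is proven in Appendix \ref{app:osc}. We write $\mean t=1+|t|$.

\begin{lemma}\label{lem:disp}
There is $\delta\in(0,1/4)$ such that, uniformly in $x$, $P$ and small $\lambda\ge0$,
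\[
\Bigl|\int e^{i(k\cdot x+t\tw(k))}\rmd k\Bigr|\le C\mean t^{-1-2\delta},\qquad
\Bigl|\int e^{it(\tw(k)\pm\tw(P-k))}\rmd k\Bigr|\le C\begin{cases}\mean t^{-\delta}&(+),\\ \mean{t|P|}^{-\delta}&(-).\end{cases}
\]
\end{lemma}

For times bounded in terms of $\lambda$, the same bounds hold on $\Lambda$ when $L$ is large. Let $Q$ project a pair of legs onto total wave number $|P|\le\rho$, and let $Q'$ project onto $|P|\le\lambda^{1/2}$. Under a contact operator, $P$ becomes the wave number of the free variable $x$.

\begin{lemma}\label{lem:inv}
Let $\GG_t$ be the tensor product of an operator $U_t+O(\lambda^2t)$ on the legs in $I$ and a contraction on all other variables. Then $\norm{Z(1-Q)\phi}$ for $|I|=2$, and $\norm{Z\phi}$ for $|I|=3$, are
\[
\lesssim\sup_{0\le t\le\ell_1}\norm{\GG_t\phi-\phi}+\lambda^b\norm\phi .
\]
\end{lemma}

\begin{proof}
Replace $\phi$ by $\GG_t\phi$, drop the contraction, and average the square over $t\le\ell_1$. By the $TT^*$ argument it suffices to bound the time average of $\norm{Z(1-Q)U_tZ^*}$ or $\norm{ZU_tZ^*}$. The first is at most $C\mean{t\rho}^{-\delta}$. The second is bounded by the $\ell^1$ norm of a product of three one-leg kernels. Using $\ell^2$ for two of them and $\ell^\infty$ for the third gives $C\mean t^{-1-2\delta}$.
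\end{proof}

\subsection{Proof of Theorem \ref{thm}}

From now on the vectors $u=(u_n)$ and $w=(w_n)$ are translation invariant and have only even degrees $n\ge2$. Put
\[
z(u)=\max_{n\ge4}\sup_Z\norm{Zu_n},\qquad z'(u)=\max_{n\ge4}\sup_Z\norm{ZQ'u_n}.
\]

\begin{proposition}\label{prop:A}
Fix $a\in(0,1/40]$, and let $\varepsilon$ be small depending on $a$. For $\eta\le\lambda^4$ there is a vector $w$ such that
\begin{gather}
\norm{w_n}\lesssim1,\qquad\norm{A_0w_n}\lesssim\lambda^{1-a}\qquad(n\le N/2),\label{eq:A1}\\
\mean{w,\phi_{\varphi_x}}=\lambda^2\kappa_L(\eta,x)+O(\lambda)\qquad(|x|\le1/\lambda),\label{eq:A2}
\end{gather}
and, for every $u$ of degree at most $N/4$,
\begin{equation}\label{eq:A3}
|\mean{w,\sL u}+\lambda^2\mean{\phi_v,u}|\lesssim\lambda^{1-a}\bigl(\lambda^{6/5}\norm u+\lambda^{3/10}z(u)+z'(u)\bigr).
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:B}
There is $b_*>0$ with the following property. Let $f$ be continuous and odd with $\norm f_2\le C$, and let $L$ be large. Then there is $u$ of degree at most $N/4$ with
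\begin{equation}\label{eq:B1}
u_2=\phi_f,\qquad\norm u\lesssim1,\qquad z(u)\lesssim\lambda,\qquad z'(u)\lesssim\lambda^{1+b_*},
\end{equation}
such that every $w$ satisfying \eqref{eq:A1} with $a=1/40$ obeys
\begin{equation}\label{eq:B2}
|\mean{w,\sL u}+\lambda^2\mean{w,\phi_{(c+\cC)f}}|\lesssim\lambda^{2+b_*}.
\end{equation}
\end{proposition}

These are proven in Sections \ref{sec:uniform} and \ref{sec:kinetic}. To deduce the theorem, take $a=\min(b_*/2,1/40)$ and $f=(c+\cC)^{-1}\varphi_x$. By Lemma \ref{lem:C}, $\norm f_2\le C$, and $f=(\varphi_x-\cC_1f)/(c+2\nu)$ is continuous. The right hand side of \eqref{eq:A3} is then $O(\lambda^{2+b})$. Comparing \eqref{eq:A3} with \eqref{eq:B2} and using \eqref{eq:A2}, we find
\[
\lambda^2\kappa_L(\eta,x)=\mean{\phi_v,\phi_f}+O(\lambda^b).
\]
The scalar product tends to $\mean{v,f}$ as $L\to\infty$. For small $\varepsilon$ the error is at most $\lambda^{2\varepsilon}$. \qed

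\section{Uniform estimates for the response}\label{sec:uniform}

Let $h=\lambda^2(\eta-\cL^*)^{-1}J$, so that $\mean{h,J^x}=\lambda^2\kappa_L(\eta,x)$. This function is translation invariant and odd under $x\mapsto-x$. Let $\Pi$ be the average over all sign changes of the momenta. It commutes with $\sW$, and on tensors it keeps the configurations with an even number of momentum legs at each site. We have $-\cS\ge1-\Pi$, $\Pi J=0$ and
$\eta\norm h^2-\gamma\mean{h,\cS h}=\lambda^2\mean{J,h}$. Hence
\begin{equation}\label{eq:energy}
\norm{(1-\Pi)h}\lesssim1,\qquad \eta\norm h^2\lesssim\lambda^2 .
\end{equation}
The second bound degenerates as $\eta\to0$. We first replace it by a very large bound that does not depend on $\eta$, and then improve that bound.

\subsection{A rough bound}

Let $K$ denote multiplication of a tensor by $e^{-\lambda^8\diam}$.

\begin{lemma}\label{lem:rough}
If $|\Lambda|\ge1/\eta$, then $\norm{K\sW^*h}\le N^{CN}$.
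\end{lemma}

\begin{proof}
Put $\sh(F)=\mean{h,\Sigma F}$. By symmetry $\sh(1)=\sh(p_x^2)=0$. Write
\[
[F]=\sum_{j\le k}\ \sum_{z_1,\dots,z_j}\norm{\partial_{z_1}\cdots\partial_{z_j}F}_{L^s(\mu)},
\]
where the $z_i$ run over all coordinates $q_x,p_x$. The absolute constants $k,s$ may increase from one occurrence to the next. Since $H$ is uniformly convex, Poincar\'e's inequality holds in $L^2$ and $L^4$ uniformly in $L$. For centred $F,F'$ it gives
\begin{equation}\label{eq:poinc}
\Bigl\Vert\sum_y\theta_y\tau_yF\Bigr\Vert_{L^4}\le C\norm\theta_2[F],\qquad
\operatorname{Var}\Sigma\Bigl(F\sum_y\theta_y\tau_yF'\Bigr)\le C\norm\theta_2^2[F]^2[F']^2 .
\end{equation}
For the second bound, differentiate one factor and apply the first bound to the other.

\emph{Step 1: moving momenta.} If $\cS F=-F$, then $\sh(\cA F)=(\eta+\gamma)\sh(F)-\lambda^2\mean{J,\Sigma F}$. Thus by \eqref{eq:energy},
\begin{equation}\label{eq:basic}
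|\sh(\Pi\cA F)|^2\lesssim\operatorname{Var}\Sigma F+\operatorname{Var}\Sigma\cA F\qquad\text{if }\cS F=-F.
\end{equation}
For general $F$ we have $\Pi\cA_xF=\Pi\cA F_x$, where $F_x$ is the part of $F$ odd in $p_x$ and even in all other momenta. Hence $|\sh(\cA_xF)|\lesssim[F]$. For neighbours $x,y$,
\[
R_{xy}:=[\cA_x,\cA_y]=p_x\partial_{p_y}-p_y\partial_{p_x},
\]
so $|\sh(R_{xy}F)|\lesssim[F]$ as well. A quarter turn followed by a flip exchanges $p_x$ and $p_y$. Therefore exchanging two momenta at distance $D$ changes $\sh(F)$ by $O(D[F])$.

\emph{Step 2: sending energy to infinity.} Suppose that $F$ depends on the momenta only in a cube $B$ of side $D\le L/4$, or on no momenta, in which case $B$ is empty and $D=1$. We claim that
\begin{equation}\label{eq:theta}
\vartheta(y):=\sh\bigl((p_y^2-1)F\bigr)=O(D^C[F]),\qquad y\notin B.
\end{equation}
We may assume that $F=\Pi F$ and $\mean F=0$. Let $M_y=p_y^2\partial_{q_y}-\cU_y$. For neighbours $y,y'\notin B$ put $s_{yy'}=p_{y'}M_yF-p_yM_{y'}F$. Then
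\[
\cS s_{yy'}=-s_{yy'},\qquad\Pi\cA s_{yy'}=[M_{y'},M_y]F=(p_{y'}^2-p_y^2)F.
\]
Apply \eqref{eq:basic} to $\sum\theta_{yy'}s_{yy'}$. The terms containing $\partial_{q_y}F$ or $\partial_{q_{y'}}F$ are summable over the bonds. The other terms, and their images under $\cA$, are products of centred functions as in \eqref{eq:poinc}. By duality, $\norm{\nabla\vartheta}_{\ell^2(\Lambda\setminus B)}\lesssim[F]$.

For $d\ge3$, the oscillation of a function on $\Lambda$ is at most $C$ times the $\ell^2$ norm of its gradient. Extend $\vartheta$ into $B$ by one of its boundary values. It follows that the oscillation of $\vartheta$ is $O(D^C[F])$. By H\"older's inequality and \eqref{eq:poinc}, its mean over $\Lambda\setminus B$ is at most $CD^d|\Lambda|^{-1/2}\norm h[F]$. This proves \eqref{eq:theta}.

\emph{Step 3: integrating out the variables.} Let $x\in B$. By Step 1 we may assume that $x$ has a neighbour $y\notin B$. Then
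\[
(p_x-\partial_{p_x})F=R_{xy}(p_yF)+(p_y^2-1)\partial_{p_x}F,
\]
so $\sh((p_x-\partial_{p_x})F)=O(D^C[F])$. The difference between $F$ and its average over $p_x$ has the form $(p_x-\partial_{p_x})F'$ with $[F']\le C[F]$, by the Ornstein--Uhlenbeck semigroup. We can thus integrate out all momenta at a cost $O(D^C[F])$.

For a function of $q$ alone, Appendix \ref{app:gibbs} gives $F-\mean F=\sum_x(\cU_x-\partial_{q_x})F_x'$, where the $F_x'$ depend only on $q$ and $\sum_x[F_x']\le C[F]$. Moreover,
\[
(\cU_x-\partial_{q_x})F'_x=-\cA_x(p_xF'_x)+(p_x^2-1)\partial_{q_x}F'_x .
\]
Steps 1 and 2 apply to the two terms. We conclude that $|\sh(F)|\lesssim D^C[F]$.

\emph{Step 4: polynomials.} Let $\phi\in\cF_n$ be translation invariant and supported in $\diam\le D\le L/10$. Then $\sW\phi=\Sigma F$, where $F=|\Lambda|^{1/2}\sW\operatorname{Sym}(1_{x_1=0}\phi)$. By \eqref{eq:gram}, $F$ and each of its derivatives of bounded order are $O(\norm\phi)$ in $L^2$. For a polynomial of degree $n$ and a log-concave measure, $\norm F_{L^s}\le(Csn)^n\norm F_{L^2}$ with a universal $C$ \cite{CW}. Hence $|\mean{h,\sW\phi}|\le N^{CN}D^C\norm\phi$. For $D>L/10$ this follows from \eqref{eq:energy}. Summing over $D$ with the weight $K$ costs a factor $\lambda^{-C}\le N^N$.
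\end{proof}

\subsection{Products of long wave energy modes}

Let $\chi$ be the uniform probability on $\{|x|_\infty\le\ell_0\}$. Then $|\hat\chi(P)|\le C/(\ell_0|P|)$ and $|1-\hat\chi(P)|\le C\ell_0|P|$. We call a map into $\cF_2$ \emph{slow} if it has the form
\[
\sR\beta=\sum_{\alpha\le C}\sum_x(\chi_\alpha*\beta_\alpha)(x)\,\tau_x\phi_\alpha,\qquad
\norm{\phi_\alpha}_{\ell^1}\le C,\quad|\hat\chi_\alpha|\le1,\quad\norm{\chi_\alpha}_2\le\lambda .
\]
By the Schwarz inequality, two slow maps whose pairs have exactly one leg in common satisfy
\begin{equation}\label{eq:overlap}
\norm{(\sR^*\otimes1)(1\otimes\sR')}\le C\lambda .
\end{equation}
Let $\iota=\sqrt{(2m-1)!!}\operatorname{Sym}:\cF_2^{\otimes m}\to\cF_{2m}$.

\begin{lemma}\label{lem:iota}
Let $\sR,\sR'$ be slow with norms at most $1+C/N$, and let $2m\le N$. For symmetric $V,V'$,
\[
\mean{\iota\sR^{\otimes m}V,\iota\sR'^{\otimes m}V'}=\mean{\sR^{\otimes m}V,\sR'^{\otimes m}V'}+O(\lambda)\norm V\norm{V'}.
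\]
The same holds for symmetric tensors in which up to two factors come from arbitrary slow maps.
\end{lemma}

\begin{proof}
View $\phi=\sR\beta$ and $\phi'=\sR'\beta'$ as symmetric matrices. The symbol of the left hand side is
\[
\det(1-2\phi\phi')^{-1/2}=\exp\sum_{l\ge1}\frac{2^{l-1}}l\operatorname{tr}(\phi\phi')^l .
\]
The term $l=1$ gives $(\sR^*\sR')^{\otimes m}$, which is bounded. The $l$th term contains $\lfloor l/2\rfloor$ disjoint overlaps \eqref{eq:overlap}, so its kernel has norm at most $C^l\lambda^{\lfloor l/2\rfloor}$. Now use \eqref{eq:rule}. For the last statement, add the other maps to $\sR$ and $\sR'$ as new components multiplied by $1/N$.
\end{proof}

Let $\sR_e$ and $\sR_j$ be the slow maps built from $\chi$ and the quadratic forms $\frac12p_0^2+\frac12q_0(\tw^2q)_0$ and $(j_0^i)_{i\le d}$, respectively. The harmonic flow conserves the total energy and the total current. Hence
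\begin{equation}\label{eq:cons}
A_0\sR_e=\sR_j\nabla,\qquad A_0\sR_j=\sR_s\nabla
\end{equation}
for some slow map $\sR_s$. With $c_v=\int(\partial_1\tw)^2>0$, we have, as Fourier multipliers,
\begin{equation}\label{eq:RR}
\sR_j^*\sR_e=0,\qquad|\sR_e^*\sR_e-\hat\chi^2|+|\sR_j^*\sR_j-c_v\hat\chi^2|\le C|P|\hat\chi^2 .
\end{equation}
Here the integral in $c_v$ is understood as its Riemann sum. In particular, $\norm{\sR_e}\le1+C/\ell_0$.

Put $\sR=(\sR_e,\sR_j)$. Let $\sE_0$ and $\sJ_0$ be the restrictions of $\iota\sR^{\otimes m}$ to symmetric tensors with no current factor and exactly one current factor, respectively. The former are symmetric functions $V$ on $\Lambda^m$, and the latter are vector fields $\psi$ on $\Lambda^m$. Lemma \ref{lem:iota} gives $\norm{\sE_0}+\norm{\sJ_0}\lesssim1$.

We also need the anharmonic versions. Let $\sW_e$ be the Wick map of the variables $\chi*e$ and $\chi*j$ under $\mu$. Define $\sE$ and $\sJ$ as the corresponding restrictions of $\sW^*\sW_e$, for $1\le m\le N/2$. A cumulant of one current and any number of energies vanishes. Therefore
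\begin{equation}\label{eq:exact}
\Pi\sW_eV=\sW_eV,\qquad\sW^*\cA\sW_eV=\sJ\nabla V .
\end{equation}

\begin{lemma}\label{lem:E}
The blocks from $m$ factors to degree $n$ satisfy
\[
\norm{(\sE-\sE_0)_{n,m}}+\norm{(\sJ-\sJ_0)_{n,m}}\lesssim\min(\lambda,\lambda^{|n-2m|/40}).
\]
Moreover, $\norm{(\sJ-\sJ_0)^*\phi}\lesssim\lambda\sup_Z\norm{Z\phi}$ for $\phi\in\cF_n$, and $\norm{\sJ_{2,m}}\lesssim\lambda^{6/5}$ for $m\ge2$.
\end{lemma}

\begin{proof}
The symbol of $\sW^*\sW_e$ is the exponential of the sum of the cumulant terms with $r\ge2$ and $s\ge1$. The harmonic value of the $(2,1)$ term produces $\sE_0$ and $\sJ_0$. By Jensen's inequality, convolving $s$ variables with $\chi$ and restricting to a diagonal has norm at most $\ell_0^{-d(s-1)/2}\le\lambda^{6(s-1)/5}$. By Lemma \ref{lem:cum}, every other term therefore has norm at most $(r+s)^{C(r+s)}\lambda^\sigma$, where $\sigma=1$ for the rest of the $(2,1)$ term and otherwise
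\[
\sigma=\lceil(r-2s)_+/4\rceil+\tfrac65(s-1)\ge\max\bigl(1,(r+s)/10\bigr).
\]
Expand the exponential of these terms and use \eqref{eq:rule}. A contribution to the block $(n,m)$ has $\sum(r+s)\ge|n-2m|/2$, which gives the first bound. The adjoint of each contribution starts with a summable vertex on at least two legs, which gives the second. The block $(2,m)$ consists of the single cumulant with $(r,s)=(2,m)$.
\end{proof}

These operators nearly commute with the weight. If $\mathsf T$ is a block of $\sL,\sE,\sE_0,\sJ$ or $\nabla$, or its adjoint, then
\begin{equation}\label{eq:weight}
\norm{K\mathsf TK^{-1}-\mathsf T}\le\lambda^5\norm{\mathsf T}+\lambda^N .
\end{equation}
To see this, let $\mathsf T_j$ be the part of $\mathsf T$ which changes $\diam$ by $j$. It is a Fourier coefficient of $e^{is\diam}\mathsf Te^{-is\diam}$, so $\norm{\mathsf T_j}\le\norm{\mathsf T}$. The terms $|j|\le1/\lambda$ thus contribute at most $C\lambda^6\norm{\mathsf T}$. For $|j|>1/\lambda$, one of the cumulants must extend over a distance at least $|j|/C$, since $\ell_0\ll1/\lambda$. Schur's test then gives $\norm{\mathsf T_j}\le N^{CN}e^{-|j|/(CN)}$, and these terms contribute less than $\lambda^N$.

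\subsection{An inequality for the harmonic crystal}

The next lemma says that a vector which is almost invariant under the flips and the harmonic flow is close to a combination of products of energy modes.

\begin{lemma}\label{lem:obs}
Let $w\in\cF_n$, $n=2m\le N$. There is $V'$ with $\norm{V'}\le2\norm w$, all of whose wave numbers satisfy $|P_l|\le\rho$, such that
\[
\norm{w-\sE_0V'}+\norm{V'-\sE_0^*w}\lesssim\norm{(1-\Pi)w}+\ell_1\norm{A_0w}+\lambda^b\norm w .
\]
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to the right hand side. Then $U_tw\approx w$ for $t\le\ell_1$. Let $\mathsf P_1$ be the indicator that leg $1$ is a momentum leg. Let $\mathsf D_{1j}$ be the indicator that legs $1$ and $j$ are momentum legs at the same site. In the range of $\Pi$ every momentum leg has a partner, and the partner is unique unless three legs coincide. Hence Lemma \ref{lem:inv} gives
\begin{equation}\label{eq:partner}
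\mathsf P_1w\approx\sum_{j\ge2}Q_{1j}\mathsf D_{1j}w .
\end{equation}
We conjugate the operators in \eqref{eq:partner} by $U_t$ and average over $t\le\lambda^{-1/2}$. The average of $\mathsf P_1$ is $\frac12+O(\lambda^{1/2})$. At fixed total wave number $P$, the operator $\mathsf D$ is the projection on $(e^++e^-)/\sqrt2$, where $e^\pm$ are the unit vectors representing the densities $\frac12(X_{x,2}^2\pm X_{x,1}^2)$. The two legs of $e^+$ lie in opposite branches, so $\norm{A_0e^+}\le C|P|$. Those of $e^-$ lie in the same branch, so $|\mean{e^-,U_te^-}|\le C\mean t^{-\delta}$. Thus the average of $Q\mathsf D$ is $\frac12\se+O(\lambda^b)$, where $\se$ projects on $e^+$ with $|P|\le\rho$. It follows that $w\approx\sum_j\se_{1j}w$. By symmetry,
\begin{equation}\label{eq:M}
(m-\mathcal M_n)w\approx0,\qquad\mathcal M_n:=\sum_{i<j\le n}\se_{ij}.
\end{equation}

We have $\se=\sR_0\sR_0^*$, where the slow partial isometry $\sR_0$ is built from $e^+$ and the sharp cut-off $|P|\le\rho$. Let $B=\sqrt{n-1}\,\sR_0^*\otimes1$, acting from $\cF_n$ to $\ell^2(\Lambda)\otimes\cF_{n-2}$. By \eqref{eq:overlap}, $\norm{\se_{12}\se_{13}}\le C\lambda$. Hence
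\[
B^*B=\mathcal M_n/m,\qquad\norm B^2\le1+CN\lambda,\qquad B(m-\mathcal M_n)=(m-1-\mathcal M_{n-2})B+O(\lambda).
\]
So \eqref{eq:M} passes to every $B^kw$, and $B^kw\approx B^*B^{k+1}w$. The errors add up, since all powers of $B$ have norm at most $2$. With $V'=B^mw$ we get $w\approx B^{*m}V'=\iota\sR_0^{\otimes m}V'$. On $|P|\le\rho$ the maps $\sR_0$ and $\sR_e$ differ by at most $C\ell_0\rho$. Lemma \ref{lem:iota} now gives both claims.
\end{proof}

Set $\ell=\lambda^{-1+a}$. For a vector field $\psi$ on $\Lambda^m$, let $D\psi$ be the collection of all first differences of its components. Then $\norm{D\psi}^2=\norm{\nabla^*\psi}^2+\norm{\operatorname{curl}\psi}^2$.

\begin{lemma}\label{lem:harm}
For $w\in\cF_{2m}$ and a symmetric vector field $\psi$ on $\Lambda^m$, put $Y=\norm w+\ell\norm\psi$ and
\[
\zeta=\norm{(1-\Pi)w}+\ell\norm{A_0w+\sJ_0\psi}+\norm{\sE_0^*w-\ell^2\nabla^*\psi}+\ell^2\norm{\operatorname{curl}\psi}.
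\]
Then $Y\lesssim\zeta$.
\end{lemma}

\begin{proof}
We may assume $\zeta\le Y$. Then $\ell^2\norm{D\psi}\lesssim Y$ and $\ell\norm{A_0w}\lesssim Y$. Since $\ell_1/\ell\le\lambda^b$, Lemma \ref{lem:obs} gives
\begin{equation}\label{eq:Vp}
\norm{w-\sE_0V'}+\norm{V'-\ell^2\nabla^*\psi}\lesssim\zeta+\lambda^bY .
\end{equation}
By \eqref{eq:cons}, $A_0\sJ_0\psi$ is a sum of products of slow maps applied to components of $D\psi$. Lemma \ref{lem:iota} therefore gives $\norm{A_0\sJ_0\psi}\lesssim\norm{D\psi}$. By \eqref{eq:RR}, $(\sR^*\sR)^{\otimes m}$ acts on vector fields as a multiplier $c_v+O(\ell_0\max_l|P_l|)$. Using Lemma \ref{lem:iota} again,
\begin{align*}
\norm{\sJ_0\psi}^2&=c_v\norm\psi^2+O(\lambda\norm\psi^2+\ell_0\norm\psi\norm{D\psi}),\\
\mean{\sE_0V',A_0\sJ_0\psi}&=-c_v\mean{V',\nabla^*\psi}+O(\lambda^b\norm{V'}\norm{D\psi}).
\end{align*}
On the other hand, $\ell^2\norm{\sJ_0\psi}^2=\ell^2\mean{w,A_0\sJ_0\psi}+O(\zeta Y)$, because $A_0$ is skew-adjoint. Inserting \eqref{eq:Vp}, we obtain
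\[
c_v\bigl(\ell^2\norm\psi^2+\norm{V'}^2\bigr)\lesssim\zeta Y+\lambda^bY^2 .
\]
With \eqref{eq:Vp} this gives $Y^2\lesssim\zeta Y+\lambda^bY^2$, and the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:A}}

Define the translation invariant functions $V=(V_m)_{m\le N/2}$ by
\begin{equation}\label{eq:V}
\sE_0^*(\sW^*h-\sE V)=\ell^2\nabla^*\nabla V .
\end{equation}
By Lemmas \ref{lem:iota} and \ref{lem:E}, the operator $\sE_0^*\sE+\ell^2\nabla^*\nabla$ differs by $O(\lambda)$ from the multiplier $(\sR_e^*\sR_e)^{\otimes m}+\ell^2\nabla^*\nabla$. This multiplier is at least $1/2$, since $\ell\gg N\ell_0$. By \eqref{eq:weight}, the operator stays boundedly invertible after conjugation by $K$. Thus $V$ exists, and $\norm{KV}\le N^{CN}$ by Lemma \ref{lem:rough}. Put
\[
w=K\sW^*(h-\sW_eV),\qquad\psi=K\nabla V,\qquad Y_n=\norm{w_n}+\ell\norm{\psi_{n/2}}\le N^{CN}.
\]
By \eqref{eq:energy} and \eqref{eq:exact}, $\norm{(1-\Pi)w}\lesssim1$. In degrees $n\le N-2$ the equation for $h$ becomes
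\begin{equation}\label{eq:w}
K\sL^*K^{-1}w=-\lambda^2K\sW^*J+\eta K\sW^*h+K\sJ K^{-1}\psi ,
\end{equation}
and here $\eta\norm h\lesssim\lambda^3$.

We apply Lemma \ref{lem:harm} in degree $n\le N-2$. The second term of $\zeta$ is estimated by \eqref{eq:w}, \eqref{eq:rem} and Lemma \ref{lem:E}. The third is estimated by \eqref{eq:V}, and the fourth by $\operatorname{curl}\nabla V=0$. In each case \eqref{eq:weight} removes the weight. The result is
\begin{equation}\label{eq:hier}
Y_n\lesssim\zeta_n\lesssim1+\lambda^a\max_{n'\le n+2}Y_{n'}+\sum_{n'}\min(\lambda,\lambda^{|n-n'|/40})Y_{n'} .
\end{equation}
Let $\mathcal Y=\max_n\lambda^{a(n-N/2)_+/4}Y_n$. The term $n=N$ is at most $\lambda^{aN/8}N^{CN}\le1$ if $\varepsilon$ is small. For the other terms \eqref{eq:hier} gives $\mathcal Y\lesssim1+\lambda^{a/2}\mathcal Y$. Hence $\mathcal Y\lesssim1$, and $Y_n+\zeta_n\lesssim1$ for $n\le N/2$. This proves \eqref{eq:A1}.

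Write $J^x=\sW\phi$. Since $\Pi J^x=0$, we have $\mean{w,K^{-1}\phi}=\mean{h,J^x}$. For $|x|\le1/\lambda$ we have $K^{-1}\phi=\phi_{\varphi_x}+O(\lambda)$. This gives \eqref{eq:A2}.

Finally, pair \eqref{eq:w} with $u$. Since $K\sW^*J=\phi_v+O(\lambda)$,
\[
\mean{w,\sL u}+\lambda^2\mean{\phi_v,u}=\mean{\psi,\sJ^*u}+O(\lambda^3\norm u).
\]
The terms with $2m>N/2$ are at most $\lambda^{N/160}N^{CN}\norm u$ and are negligible. For the others $\norm{\psi_m}\lesssim\lambda^{1-a}$. Also $\psi_1=0$, because $V_1$ is constant. So by Lemma \ref{lem:E}, $u_2$ contributes $O(\lambda^{1-a}\lambda^{6/5}\norm u)$. For $n\ge4$ the same lemma bounds $(\sJ-\sJ_0)^*u_n$ by $\lambda z(u)$. The operator $\sJ_0^*$ starts by applying $\sR_j^*$ to a pair of legs, and $|\hat\chi|\le C\lambda^{3/10}$ for $|P|>\lambda^{1/2}$. Hence $\norm{\sJ_0^*u_n}\lesssim z'(u)+\lambda^{3/10}z(u)$. This proves \eqref{eq:A3}. \qed

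\section{Kinetic theory of the collision cascade}\label{sec:kinetic}

This section uses two more parameters, $\Theta=\lambda^{-b_1}$ and $t_0=\lambda^{-b_2}$. They are chosen below, with $b_2\ll b_1\ll\delta$. Exponents written $b_0$ are positive and independent of $b_1$ and $b_2$.

\subsection{Damped phonons}

Let $C_t$ have Fourier transform $\cos(\tw t)/\tw^2$, and let $m_t$ be the Fourier transform of $6C_t^3$. Wick's rule gives, on a single leg,
\[
A_+^*U_tA_+=m_t\,|2\rangle\langle2|,\qquad A_-U_tA_+=-\tw^{-1}\dot m_t\,|1\rangle\langle2|,
\]
where $1,2$ label the components of $X$. Define the one-leg operators
\[
\sigma_+=\int_0^{t_0}A_+^*U_tA_+U_{-t}\,\rmd t,\qquad\sigma_-=\int_0^{t_0}A_-U_tA_+U_{-t}\,\rmd t .
\]
They are bounded, since $|m_t|+|\dot m_t|\le C\mean t^{-1-2\delta}$. Let $g$ act on the branch $A_0=i\tw$, spanned by $|1\rangle-i|2\rangle$, as multiplication by
\begin{equation}\label{eq:g}
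g(k)=\frac c2+\frac12\int_0^{t_0}m_t(k)e^{-i\tw t}\rmd t+\frac{im_0(k)}{2\tw},
\end{equation}
and on the other branch by the complex conjugate. In \eqref{eq:g} we use the infinite volume $m_t$, which differs negligibly from the finite volume one. Write $\operatorname{Re}g=c/2+\nu_*$. By \eqref{eq:nu}, $\nu_*-\nu$ tends to zero uniformly as $\lambda\to0$. Let a bar denote the part of an operator which is diagonal in the branches. An integration by parts gives
\begin{equation}\label{eq:sigma}
\operatorname{Re}\bar\sigma_+=\nu_*+O(t_0^{-1}),\qquad\bar\sigma_-=\frac c2-g+O(t_0^{-1}).
\end{equation}

Set $G_t=\exp t(A_0-\lambda^2\dG(g))$ and $\nu_0=\frac14\min\nu$. On one leg $\norm{G_t}\le e^{-2\nu_0\lambda^2t}$, and the kernel satisfies
\begin{equation}\label{eq:Gsup}
\sup_x|G_t(x)|\le C\mean t^{-1-\delta}e^{-2\nu_0\lambda^2t}.
\end{equation}
Indeed, the derivatives of $g-c/2$ of order at most $d$ are bounded by $Ct_0^C$. So the kernel of $e^{-\lambda^2tg}$ has $\ell^1$ norm at most $C$ for $t\le1/\lambda$, and at most $Ct_0^Ce^{-3\nu_0\lambda^2t}$ for all $t$. For $t\ge1/\lambda$ we have $t_0^C\le t^\delta$. Now use Lemma \ref{lem:disp}. On $\Lambda$, the periodization error is negligible for $t\le\sqrt L$, and for larger $t$ the spare exponential factor suffices.

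The operator $A_+$ is a sum of operators $A_+^{(l)}$, which replace leg $l$ by three \emph{new} legs. The other legs are called \emph{old}.

\begin{lemma}\label{lem:contact}
Let $Z$ be a contact operator on a set $I$ of two or three legs, and let $G_t$ act on $I$. If $I$ contains a new leg, then
\begin{equation}\label{eq:K1}
\norm{ZG_tA_+^{(l)}}\le C\mean t^{-1-\delta}e^{-2\nu_0\lambda^2t}.
\end{equation}
For a pair containing a new leg, $\norm{QA_+^{(l)}}\le C\rho^{d/2}$ and $\norm{Q'A_+^{(l)}}\le C\lambda^{d/4}$. If $|I|=3$, then
\begin{equation}\label{eq:K2}
\int_0^\infty e^{2\nu_0\lambda^2t}\norm{ZG_t\phi}^2\rmd t\le C\norm\phi^2,\qquad
\Bigl\Vert\int_0^\infty G_tZ^*\phi(t)\rmd t\Bigr\Vert^2\le C\int_0^\infty\norm{\phi(t)}^2\rmd t .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $I$ contains $r$ new legs, created at $y$ and evaluated near $x$. Up to bounded operators, the kernel is a product of $r$ shifted copies of $G_t(x-y)$. If $r=1$, both $x$ and $y$ occur in the input and in the output, so the operator is a multiplication and we need the supremum of the kernel. If $r=2$, the third new leg records $y$, and the $\ell^2$ norm of the kernel suffices. If $r=3$, we use the $\ell^1$ norm. In each case \eqref{eq:Gsup} and the $\ell^2$ bound on $G_t$ give \eqref{eq:K1}.

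The three new wave numbers have a bounded amplitude, subject only to their sum being fixed. Restricting one of them, or the sum of two, to a ball therefore gains the square root of its volume. This gives the bounds for $Q$ and $Q'$.

For \eqref{eq:K2}, let $y(t)=\int_0^tG_{t-s}Z^*\phi(s)\rmd s$. Since $G_t$ is a contraction semigroup,
\[
\norm{y(t)}^2\le2\int_0^t|\mean{Zy(s),\phi(s)}|\rmd s\le2\int_0^\infty\norm{ZG_sZ^*}\rmd s\int_0^t\norm{\phi(s)}^2\rmd s .
\]
The first factor is bounded as in the case $r=3$. This proves the second inequality. The same argument for $e^{\nu_0\lambda^2t}G_t^*$ gives the first by duality.
\end{proof}

\subsection{The cascade and its flux}

The vector in Proposition \ref{prop:B} is defined by
\begin{equation}\label{eq:u}
u_2=\phi_f,\qquad u_{n+2}=\lambda\int_0^\infty G_tA_+u_n\,\rmd t\qquad(n+2\le N/4).
\end{equation}
The recursion has of order $N$ steps, so we cannot lose even a constant factor in each. We also need to know that the legs of $u_n$ are unlikely to meet again. We obtain both facts together, by following $u_n$ along with all its possible future meetings.

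A \emph{detector} $\mathsf Z$ is one of the following maps:
\begin{itemize}
\item[(D1)] the projection $Q$ on two legs;
\item[(D2)] $\phi\mapsto(e^{\nu_0\lambda^2s}ZG_s\phi)_{s\ge0}$, with values in $L^2(\rmd s)$, for a contact operator $Z$ on three legs;
\item[(D3)] the same map for a contact operator on two legs.
\end{itemize}
Detectors of the first two types have norm at most $C$, by \eqref{eq:K2}, and we call them bounded. In all cases $\mathsf ZG_t=G_t^{\mathsf Z}\mathsf Z$ for a semigroup with $\norm{G_t^{\mathsf Z}}\le e^{-\nu_0\lambda^2t}$. For (D2) and (D3) this is the damped shift in $s$. A detector on $r$ legs acts on $\cF_n$ as the annihilation operator $\mathbf Z=\sqrt{n!/(n-r)!}\;\mathsf Z\otimes1$. On the range of a product of detectors, let $\GG_t$ be the tensor product of the semigroups $G_t^{\mathsf Z}$ with $G_t$ on the remaining legs.

\begin{lemma}\label{lem:return}
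Let $y$ lie in such a range, and let $(B,\sigma)$ be $(A_+^*,\sigma_+)$ or $(A_-,\sigma_-)$. Then
\[
\Bigl\Vert\int_0^\infty\!B\GG_tA_+y\,\rmd t-\dG(\sigma)y\Bigr\Vert\lesssim
t_0^{-\delta}\norm y+t_0^C\Bigl(\lambda^{b_0}\norm y+\sup_{t\le\ell_1}\norm{\GG_ty-y}+\sup_{\mathbf Z}\norm{\mathbf Zy}\Bigr),
\]
where the last supremum is over bounded detectors.
\end{lemma}

\begin{proof}
We sort the terms by the number $r$ of new legs among the three which $B$ annihilates. If $r=0$, apply the second inequality of \eqref{eq:K2} to the new legs. What remains is a detector (D2) on the old legs.

If $r\ge1$, the times $t>t_0$ contribute $O(t_0^{-\delta}\norm y)$ by \eqref{eq:K1}. Let $t\le t_0$, so that the kernel of $G_t$ has $\ell^1$ norm at most $Ct_0^C$. For $r=1,2$, such kernels join leg $l$ to an old leg. These terms are therefore $O(t_0^C\sup_Z\norm{Zy})$. We split $Zy$ with $Q$, and use (D1) and Lemma \ref{lem:inv}.

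For $r=3$, the term equals $(BG_tA_+G_t^{-1})^{(l)}\GG_ty$. Replacing $\GG_ty$ by $y$, and $G_t$ by $U_t$ on leg $l$ and the new legs, gives $\dG(\sigma)y$.
\end{proof}

Consider words $\mathbf Z_1\cdots\mathbf Z_k$, $k\ge0$, with at most one detector of type (D3). For $y$ in the range of such a word, define its flux by
\[
\mathcal D(y)^2=\mean{y,(\dG(\nu_*+c/2)+\nu_0k)y}.
\]
Then $\nu_0\norm y^2\le\mathcal D(y)^2\lesssim\norm y^2$. Put $D_2=\norm{u_2}$. For $n\ge4$, let $D_n$ be the supremum of $\Theta^k\mathcal D(\mathbf Z_1\cdots\mathbf Z_ku_n)$ over all these words.

\begin{lemma}\label{lem:flux}
We have $D_n\lesssim e^{-n/(C\sqrt N)}$ for $n\le N/4$.
\end{lemma}

\begin{proof}
Fix a word and write $y_n=\mathbf Z_1\cdots\mathbf Z_ku_n$. Commute the detectors through $A_+$ in \eqref{eq:u}. This gives
\[
y_{n+2}=y'+y'',\qquad y'=\lambda\int_0^\infty\GG_tA_+y_n\,\rmd t .
\]
In the terms of $y''$, one, two or three detectors act on new legs and the others act on $u_n$. Select one of the former, taking the detector (D3) if it is among them. The others among them are bounded. By Lemma \ref{lem:contact}, the selected detector contributes at time $t$ at most
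\[
C\mean t^{-1/2-\delta}e^{-2\nu_0\lambda^2t}\qquad\text{or}\qquad C\rho^{d/2}e^{-2\nu_0\lambda^2t}.
\]
After integration and multiplication by $\lambda$, these give $C\lambda^{2\delta}$ and $C\rho^{d/2}/\lambda$. Hence
\begin{equation}\label{eq:source}
\norm{y''}\lesssim\lambda^{b_0}\Theta^{3-k}D_n .
\end{equation}
For $n=2$ no detector can remain on $u_2$, since $A_+$ needs a leg to act on. The same commutation, applied to $G_tu_n-u_n=-\lambda\int_0^tG_sA_+u_{n-2}\rmd s$, shows that
\begin{equation}\label{eq:slow}
\sup_{t\le\ell_1}\norm{\GG_ty_n-y_n}\lesssim\lambda^{1/10}\Theta^{3-k}D_{n-2}\qquad(n\ge4).
\end{equation}

The generator of $\GG_t$ maps $y'$ to $-\lambda A_+y_n$. Taking the scalar product with $y'$ gives the flux inequality
\begin{equation}\label{eq:flux}
\mathcal D(y')^2\le\operatorname{Re}\int_0^\infty\mean{y_n,A_+^*\GG_tA_+y_n}\,\rmd t .
\end{equation}
For $n=2$, $y'$ vanishes unless $k=0$, and then \eqref{eq:K1} bounds every term in \eqref{eq:flux}. With \eqref{eq:source} this gives $D_4\lesssim1$.

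For $n\ge4$ we apply Lemma \ref{lem:return} to \eqref{eq:flux}. Adding a bounded detector gives another admissible word, so $\norm{\mathbf Zy_n}\le C\Theta^{-k-1}D_n$. Next we replace $\sigma_+$ by $\bar\sigma_+$. For this we use $\norm{\GG_t^*y-y}^2\le2\norm y\norm{\GG_ty-y}$ and \eqref{eq:slow} to replace $\sigma_+$ by $G_t\sigma_+G_t^{-1}$, and average over $t\le\ell_1$. By \eqref{eq:sigma} we obtain
\[
\mathcal D(y')^2\le\mean{y_n,\dG(\nu_*)y_n}+O(\varsigma)\,\Theta^{-2k}\max(D_n,D_{n-2})^2,\qquad
\varsigma=t_0^{-\delta}+t_0^C(\Theta^{-1}+\Theta^3\lambda^{b_0}).
\]
Choose first $b_1$ and then $b_2$ so small that $\varsigma\le\lambda^b$. Since $\nu_*\le C$ and $c\ge N^{-1/2}$, we have $\nu_*\le(1-N^{-1/2}/C)(\nu_*+c/2)$. Together with \eqref{eq:source} this yields
\[
D_{n+2}\le\bigl(1-N^{-1/2}/C\bigr)D_n+\lambda^b\max(D_n,D_{n-2}).
\]
As $\lambda^b\ll N^{-1/2}$, the lemma follows by induction.
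\end{proof}

\subsection{Proof of Proposition \ref{prop:B}}

Lemma \ref{lem:flux} gives $\norm u\lesssim1$. Apply a two-leg contact operator to \eqref{eq:u}. If both legs are old, then $n\ge4$. The second inequality of \eqref{eq:K2} and the detector (D3) bound these terms by $O(\lambda/\Theta)$. If one leg is new, \eqref{eq:K1} gives $O(\lambda)$. With $Q'$ inserted, this improves to
\[
\lambda\int_0^\infty\min(\mean t^{-1-\delta},\lambda^{d/4})\,\rmd t\le C\lambda^{1+b}.
\]
This proves \eqref{eq:B1}.

We turn to \eqref{eq:B2}. The top component $u_{N/4}$ is smaller than any power of $\lambda$, so the truncation can be ignored. By \eqref{eq:rem} and \eqref{eq:phif}, $\norm{A_ru}\lesssim\lambda$.

\emph{Degrees $n\ge4$.} By \eqref{eq:u}, $A_0u_n+\lambda A_+u_{n-2}=\lambda^2\dG(g)u_n$. In particular $\norm{A_0u_n}\lesssim\lambda$, and
\[
\lambda^{-2}(\sL u)_n=\dG(g)u_n+cSu_n+\lambda^{-1}A_-u_{n+2}+\lambda^{-1}A_\circ u_n+O(\lambda).
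\]
Lemmas \ref{lem:return} and \ref{lem:flux} give $\lambda^{-1}A_-u_{n+2}=\dG(\sigma_-)u_n+O(\lambda^b)$. By \eqref{eq:rem}, $Su_n=-N_pu_n+O(\lambda)$. The diagonal part of $N_p$ is $n/2$. So by \eqref{eq:sigma}, the diagonal parts of the first three terms cancel up to $O(\lambda^b)$. Their off-diagonal parts have the form $[A_0,\dG(g')]u_n$ with $\norm{g'}\lesssim1$, because $\tw\ge\omega_0$. The scalar product of this vector with $w_n$ is $O(\norm{A_0w_n}+\norm{A_0u_n})=O(\lambda^b)$.

The vertex $A_\circ$ has a contact operator on each side and preserves the total wave number of the pair. Splitting with $Q$, we get
\[
|\mean{w_n,A_\circ u_n}|\lesssim z(u)\sup_Z\norm{Z(1-Q)w_n}+z'(u)\norm{w_n}\lesssim\lambda^{1+b},
\]
by Lemma \ref{lem:inv} and \eqref{eq:A1}. Thus all degrees $n\ge4$ together contribute $O(\lambda^{2+b})$ to $\mean{w,\sL u}$.

\emph{Degree two.} By \eqref{eq:phif} and \eqref{eq:K1},
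\[
\lambda^{-2}(\sL u)_2=-c\phi_f+\int_0^{t_0}A_-U_tA_+\phi_f\,\rmd t+O(\lambda^b).
\]
The integral is translation invariant and odd under $x\mapsto-x$. It is therefore determined by its scalar products with the vectors $\phi_{f'}$. With $B=\sum_xa_x^*a_x^3$ one has $A_-=-A_+^*-[A_0,B]$, and so
\[
\mean{\phi_{f'},A_-U_tA_+\phi_f}=-\mean{A_+\phi_{f'},U_tA_+\phi_f}+\frac{\rmd}{\rmd t}\mean{B^*\phi_{f'},U_tA_+\phi_f}.
\]
The last scalar product vanishes at $t=0$, since $B^*\phi_{f'}$ has one momentum leg and $A_+\phi_f$ has none. At $t=t_0$ it is $O(t_0^{-1}\norm{\phi_{f'}})$, as in \eqref{eq:K1}. By Wick's rule, the first scalar product is the polarization of the Riemann sum for
\[
\frac32\int_{k_1+\dots+k_4=0}\Bigl(\sum_i\tw_if_i\Bigr)^2\prod_i\frac{\cos(\tw_it)}{\tw_i^2}.
\]
Compare this with \eqref{eq:Cform}. Replacing $\tw$ by $\omega$ costs $C\lambda t_0^2$, and extending the time integral to infinity costs $Ct_0^{-\delta}$. The Riemann sums converge because $f$ is continuous. Hence $\lambda^{-2}(\sL u)_2=-\phi_{(c+\cC)f}+O(\lambda^b)$, which completes the proof of \eqref{eq:B2}. \qed

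\section{Discussion}\label{sec:disc}

The proof shows why the flips can be much rarer than the collisions. Collisions turn a quadratic observable into observables of higher and higher degree, and by \eqref{eq:flux} the flux through the degrees does not grow. The flips damp degree $n$ at the rate $\gamma n/2$. They therefore absorb the flux at degrees of order $\lambda^2/\gamma$. Almost nothing returns to degree two, so the conductivity does not depend on where the absorption takes place.

Some noise is still needed. It supplies the first bound in \eqref{eq:energy} and all of Lemma \ref{lem:rough}, which rule out hidden slow quantities at arbitrarily long times. For $\gamma=0$ we prove nothing, not even finiteness of the conductivity. The exponent $\varepsilon$ is small, and we have not tried to optimize it.

The theorem concerns the Green--Kubo formula. It does not identify this quantity with the current in a steady state between two reservoirs. The restriction $d\ge3$ enters through the integrability of the dispersive bound and through transience in Step 2 of Lemma \ref{lem:rough}. The one-dimensional chain of \cite{ALS} would need different arguments at both places.

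\appendix

\section{Oscillatory integrals and the collision operator}\label{app:osc}

\begin{proof}[Proof of Lemma \ref{lem:disp}]
For unit mass and $d=3$, the sharp rate $t^{-7/6}$ is proven in \cite{CI}. We need uniformity in the mass, but only some rate better than $t^{-1}$. It suffices to treat $d=3$ with the mass in a compact subset of $(0,\infty)$, since further coordinates only shift the mass. Write $\tw^2=M-2\sum_i\cos k_i$. By compactness, it is enough to find a bound near each critical point of $\tw(k)-s\cdot k$ which is uniform for nearby $(s,M)$.

At a critical point $\sin k_i=s_i\tw$, and hence $\tw^2-M+2\sum_i\pm\sqrt{1-s_i^2\tw^2}=0$. The product over all signs is a polynomial in $\tw$ of degree $16$. So the critical points are isolated. The Hessian is $\tw^{-1}(\operatorname{diag}(\cos k_i)-s\otimes s)$. If no cosine vanishes, its rank is at least two. If $\cos k_i=0\ne\cos k_j$, the $(i,j)$ principal minor is $-s_i^2\tw^{-2}\cos k_j\ne0$. In both cases stationary phase in two variables gives $t^{-1}$. The remaining phase is analytic and not constant, so van der Corput's lemma gives a further power.

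If all cosines vanish, we may take $k_i=\pi/2+\xi_i$. The Hessian has rank one, with kernel $\xi_1+\xi_2+\xi_3=0$. On the kernel the cubic term is a nonzero multiple of $\xi_1\xi_2\xi_3$. A phase in two variables whose leading term is a product of three distinct real linear forms has a $D_4$ singularity. Its oscillatory integral is at most $Ct^{-2/3}$, uniformly in smooth deformations \cite{Du}. With the factor $t^{-1/2}$ from the remaining variable, this gives $t^{-7/6}$.

For the second bound consider the phases $\tw(k)+\tw(P-k)$ and $(\tw(k)-\tw(k-P))/|P|$. Complete the second family by its limits $\theta\cdot\nabla\tw$, $|\theta|=1$. Both families are then compact and consist of analytic functions. By van der Corput's lemma it suffices that no member is constant. In the second family, a constant would be zero, which is impossible because $\tw$ has a unique minimum. In the first family, constancy forces $P$ to be the maximum point $(\pi,\dots,\pi)$. Then $\tw(k)^2+\tw(P-k)^2$ is constant too, and $\tw$ would take at most two values.
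\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:C}]
Expand the square in \eqref{eq:C} at fixed time $t$. Up to bounded smooth factors, the diagonal terms are Fourier transforms of products of three free propagators. In the other terms, one of the three is replaced by the free evolution of $f$. Bound one propagator in $\ell^\infty$ and the two other factors in $\ell^2$. The diagonal terms are then at most $C\mean t^{-1-2\delta}$, and the others have this norm from $L^2$ to $C(\T^d)$. The latter have smooth kernels, so their time integral $\cC_1$ is compact. Abel summation replaces $\delta(\Omega)$ by a Lorentzian, which shows $\cC\ge0$.

The function $\omega(k)$ is the Euclidean norm of $(\omega_0,|1-e^{ik_1}|,\dots,|1-e^{ik_d}|)$, so it is strictly subadditive. Hence only the six terms with two plus signs in $\prod_{i\le4}\cos(\omega_it)=\frac1{16}\sum_\pm\cos(t\sum_i\pm\omega_i)$ are resonant. The other terms have time integral zero. This gives
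\begin{align}
\nu(k_1)&=3\,\omega_1^2\int_0^\infty\!\rmd t\int_{k_1+\dots+k_4=0}\rmd k_2\,\rmd k_3\prod_i\frac{\cos(\omega_it)}{\omega_i^2},\label{eq:nu}\\
\mean{f,\cC f}&=\frac32\int_0^\infty\!\rmd t\int_{k_1+\dots+k_4=0}\Bigl(\sum_i\omega_if_i\Bigr)^2\prod_i\frac{\cos(\omega_it)}{\omega_i^2}\qquad(f\text{ odd}).\label{eq:Cform}
\end{align}

Given $k_1$, choose $k_2$ with $\nabla\omega(k_2)\ne\nabla\omega(k_1)$. Then $k_3=k_1$ is a regular point of $\{\Omega=0\}$, so $\nu(k_1)>0$. Thus the essential spectrum of $\cC$ is strictly positive, and it remains to exclude an odd null vector $f$. Such an $f$ is continuous, and $\omega f$ is a collisional invariant by \eqref{eq:C}. Spohn \cite{Sp2} proved that if $d\ge2$, $\omega$ is smooth, and its Hessian is degenerate only on a set of codimension at least one, then every integrable collisional invariant is a linear combination of $1$ and $\omega$. This applies here, since $\omega$ is analytic with a nondegenerate minimum. Both invariants are even, so $f=0$.
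\end{proof}

\section{Estimates for the Gibbs measure}\label{app:gibbs}

Let $P_t$ be the semigroup of $\rmd q=-\nabla\cU\,\rmd t+\sqrt2\,\rmd B$. The first variation of this flow solves a linear equation with matrix $-\Phi-3\lambda q(t)^2$. It is therefore bounded entrywise by $e^{-t\Phi}$, whose rows and columns sum to $e^{-\omega_0^2t}$. The higher variations solve the same equation with sources. These are products of at least two lower variations at one site $x$, multiplied by a constant times $\lambda q_x$ or $\lambda$. Induction, stationarity and H\"older's inequality give
\[
\sum_{y_1,\dots,y_k}\norm{\partial_{y_1}\cdots\partial_{y_k}q_x(t)}_{L^s}\le C_{k,s}e^{-\omega_0^2t}\qquad(k\ge1).
\]
By the chain rule, $F'_x=\int_0^\infty\partial_{q_x}P_tF\,\rmd t$ satisfies $\sum_x[F'_x]\le C[F]$ and $F-\mean F=\sum_x(\cU_x-\partial_{q_x})F'_x$. This is the decomposition used in Lemma \ref{lem:rough}. It also gives the Helffer--Sj\"ostrand bound \cite{HS}
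\begin{equation}\label{eq:HS}
|\operatorname{Cov}(F,\tilde F)|\le\sum_{x,y}\Phi^{-1}(x,y)\norm{\partial_{q_x}F}_{L^2}\norm{\partial_{q_y}\tilde F}_{L^2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:cum}]
First consider a cumulant $\mean{F_1;\dots;F_k}$ of local monomials of degree at most four. Its arguments can be divided into two groups at distance at least $\diam/k-C$. The cumulant is a sum of at most $k^{Ck}$ products of moments, each containing a covariance between the two groups. By uniform convexity the coordinates have Gaussian tails. So \eqref{eq:HS} bounds the cumulant by $(Ck)^{Ck}e^{-\diam/(Ck)}$, and its weighted sum is at most $(Ck)^{Ck}$.

To extract the powers of $\lambda$, we may replace $\tw q$ by $q$, since $\tw$ has an exponentially decaying kernel. Gaussian integration by parts gives
\[
\mean{q_x;F_1;\dots;F_k}=\sum_y\Phi^{-1}(x,y)\Bigl(\sum_i\mean{F_1;\dots;\partial_{q_y}F_i;\dots;F_k}-\lambda\mean{q_y^3;F_1;\dots;F_k}\Bigr).
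\]
The identity for $p_x$ has $\Phi^{-1}$ replaced by $1$ and no last term. Use these identities to remove the $r$ linear arguments one after another. This produces at most $(r+s)^{C(r+s)}$ terms. Unless $(r,s)=(2,0)$, a term in which one original linear argument differentiates another vanishes, since it has a constant argument. Each new argument $\lambda q_y^3$ accounts for at most four of the linear arguments. Each energy or current accounts for at most two, or for four at the price of a factor $\lambda$. Hence every term has at least $(r-2s)/4$ factors of $\lambda$, and the first paragraph bounds what remains.

For $(r,s)=(2,0),(2,1)$, the terms without $\lambda$ give the harmonic value, and $\tw$ differs from $\omega$ by at most $C\lambda$ in the weighted norm. Odd $r$ are excluded by the symmetry $(q,p)\mapsto-(q,p)$.
\end{proof}

\end{document}
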